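\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{asser}{Assertion}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\allowdisplaybreaks

\title[Hypersurfaces with few constant power sums]{On the Chern conjecture: $O(\sqrt n\log n)$ constant power sums suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed hypersurface $M^n$ immersed in $S^{n+1}(1)$, with shape operator $A$, is isoparametric as soon as $\tr(A^k)$ is constant for all $k\le C_0\sqrt n\log n+1$, where $C_0$ is an absolute constant. Nothing is assumed about the sign of the scalar curvature or about multiplicities. In all large dimensions this strengthens the theorem of Tang and Yan, which requires $n-1$ constant traces and non-negative scalar curvature.
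\end{abstract}

\maketitle

\section{Introduction}

A hypersurface of the unit sphere is called isoparametric if its principal curvatures $\lambda_1,\dots,\lambda_n$ are constant. Equivalently, the $n$ power sums
$$f_k=\tr(A^k)=\lambda_1^k+\dots+\lambda_n^k,\qquad k=1,\dots,n,$$
are constant. Chern's conjecture \cite{Che68,CdK70}, in the strong form recorded in \cite{Ver86}, predicts that on a closed minimal hypersurface the first two already determine the rest.

\medskip
\noindent\textbf{Chern's conjecture.} \emph{A closed minimal hypersurface of $S^{n+1}(1)$ with constant scalar curvature $R_M$, that is, with constant $S=f_2$, is isoparametric.}
\medskip

One line of work studies the possible values of $S$. Simons \cite{Sim68} excluded $0<S<n$, and Peng and Terng \cite{PT83} found a second gap above $n$. For $n\ge4$ it is now known that $S>n$ forces $S>8n/5$ \cite{LXXZ26}, and that it forces $S\ge 2n$ when $f_3$ is constant too \cite{GTYZ25,Gua26}.

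A second line prescribes more power sums and aims at the full conclusion. It starts in dimension three.

\medskip
\noindent\textbf{Theorem (de Almeida--Brito \cite{dB90}, Chang \cite{Cha93}).} \emph{A closed hypersurface of $S^4(1)$ with $f_1$ and $f_2$ constant is isoparametric.}
\medskip

The proof in \cite{dB90} assumes $R_M\ge0$. Tang, Wei and Yan \cite{TWY20} carried it to higher dimensions when the principal curvatures are everywhere distinct. Tang and Yan then removed that restriction; see also \cite{CLZ26}.

\medskip
\noindent\textbf{Theorem (Tang--Yan \cite{TY23}).} \emph{Let $M^n$, $n>3$, be a closed hypersurface of $S^{n+1}(1)$. If $R_M\ge0$ and $f_1,\dots,f_{n-1}$ are constant, then $M$ is isoparametric.}
\medskip

He, Xu and Zhao \cite{HXZ26} dispensed with $R_M\ge0$ for minimal hypersurfaces of $S^5$. Further results in dimensions four and five are in \cite{DK26,GLLY26,Tao26}. Ge, Liu, Luo and Yan \cite{GLLY26} ask whether the sign condition can be removed in arbitrary dimension, and whether fewer power sums suffice. To our knowledge, all previous theorems of this kind in general dimension either prescribe $n-1$ power sums or restrict the spectrum in some other way. Our main result answers both questions, simultaneously, in all large dimensions.

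\begin{thm}\label{main}
There is an absolute constant $C_0$ with the following property. Let $M^n$, $n\ge3$, be a closed connected hypersurface immersed in $S^{n+1}(1)$, and let $m\ge C_0\sqrt n\log n$ be an integer. If $f_1,\dots,f_m$ are constant, then $M$ is isoparametric.
\end{thm}

Isoparametric hypersurfaces have $R_M\ge0$ \cite[Proposition 1.1]{TY23}. The minimal ones have $S=(g-1)n$ with $g\in\{1,2,3,4,6\}$ \cite{Mun80,PT83}. Hence:

\begin{cor}
For every $t\in(0,1)$ there is $n(t)$ such that, if $n\ge n(t)$, every closed connected hypersurface of $S^{n+1}(1)$ with $f_k$ constant for all $k\le tn$ is isoparametric. In particular $R_M\ge0$, and $S\in\{0,n,2n,3n,5n\}$ if $M$ is minimal.
\end{cor}

\begin{rem}
The constant $C_0$ is effective but large, and we do not compute it. For $m\ge n$ the theorem is just Newton's formula, so its content lies in large dimensions. We do not prove Chern's conjecture, which is the minimal case with $m=2$. Nor do we remove the hypothesis $R_M\ge0$ in the remaining low dimensions.
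\end{rem}

Tang and Yan prove their theorem for any Codazzi tensor on a closed manifold with $R_M\ge0$. In that generality neither hypothesis can be weakened in this way, so the Gauss equation is essential to Theorem \ref{main}.

\begin{prop}\label{sharp}
Let $n\ge4$. There is a Codazzi tensor $A$ with non-constant eigenvalues
\begin{enumerate}
\item[(a)] on $T^n$, for some metric, with $\tr(A^k)$ constant for $k\le n-1$;
\item[(b)] on $S^2\times T^{n-2}$, for some metric of positive scalar curvature, with $\tr(A^k)$ constant for $k\le n-2$.
\end{enumerate}
\end{prop}

Our proof does not use the differential forms of \cite{dB90,TY23}. We extend the identities of Simons and Peng--Terng to an identity containing an arbitrary polynomial. Tested on a Chebyshev polynomial, it shows that the largest principal curvatures form an isolated and almost constant cluster. This is the only source of the factor $\sqrt n$. The hypersurface is then almost invariant under the antipodal map of the corresponding curvature spheres, and likewise for the smallest principal curvatures. The two reflections spread the smallness over the whole spectrum, and an $L^2$ contraction turns smallness into constancy. The reflections are an approximate version of the classical symmetry behind M\"unzner's formula for the principal curvatures \cite{Mun80,CR15}. We also borrow the Bernstein-type estimate of Shi \cite{Shi89} and the Bochner formula of Berger and Ebin \cite{BE69}.

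Section 2 proves Proposition \ref{sharp}. Section 3 establishes the identity and constructs the reflections. Theorem \ref{main} is proved in Section 4.

\section{Codazzi tensors with non-constant eigenvalues}

We prove Proposition \ref{sharp} with warped products, a classical source of Codazzi tensors \cite[Chapter 16]{Bes87}.

\begin{proof}
Let $(N_i,g_i)$, $1\le i\le r$, be closed manifolds of dimensions $p_i$, and put $p_0=1$. The map $(\lambda_0,\dots,\lambda_r)\mapsto(\sum_ip_i\lambda_i^k)_{k=1}^r$ is a submersion where the $\lambda_i$ are distinct. So one of its level sets contains a regular arc $\lambda(t)$ with distinct coordinates. Choose $w_i(t)>0$ with $\dot w_i/w_i=\dot\lambda_i/(\lambda_0-\lambda_i)$, and let $t=t(s)$ be a non-constant periodic function. On $S^1\times N_1\times\dots\times N_r$ take the metric $ds^2+\sum w_i^2g_i$ and the tensor $\lambda_0ds^2+\sum\lambda_iw_i^2g_i$. The only non-trivial Codazzi equations are $\lambda_i'=(\lambda_0-\lambda_i)w_i'/w_i$, and they hold. The first $r$ traces are constant.

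For (a) take $n-1$ circles. For (b) take the unit $2$-sphere as $N_1$, together with $n-3$ circles. Multiplying $w_1$ by a constant changes only the term $2/w_1^2$ in the scalar curvature. So the scalar curvature is positive when this constant is small.
\end{proof}

\section{Preliminaries for the proof of Theorem \ref{main}}

\subsection{Notations}
We pass to finite connected covers of $M$ whenever convenient. Let $X$ be the position vector and $\nu$ a unit normal, with $d\nu=-dX\circ A$. The components of $\nabla A$ and $\nabla^2A$ in a principal frame are $h_{ijl}$ and $h_{ijlp}$.

Let $\Gamma$ be a large absolute constant, and put
$$d=\lceil\Gamma\sqrt n\log n\rceil,\qquad C_0=90\,\Gamma .$$
We may assume $m<n$, so that $45d\le m<n$. The letters $c,C$ denote positive absolute constants, \emph{independent of $\Gamma$}, which may change from line to line. We write $a\lesssim b$ for $a\le n^Cb$, and
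$$\eps\ \text{ denotes a positive quantity of the form }\ n^{C-c\Gamma}.$$
Thus $\eps$ absorbs fixed powers of $n$ and fixed roots, and $e^{-cd}\le\eps$. The constants are changed only a bounded number of times. Hence for $\Gamma$ large every $\eps$ is smaller than any fixed power of $1/n$ with which it is compared.

Put $\Lambda=\max_M\max_i|\lambda_i|$ and suppose $\Lambda\ge1$. The \emph{normalized scale} is obtained by dilating the sphere by $\Lambda$. In it the ambient curvature is $\kappa=\Lambda^{-2}\le1$, we have $|\lambda_i|\le1$, and the Gauss and Ricci equations give
\begin{equation}\label{ricci}
h_{jjii}-h_{iijj}=(\lambda_j-\lambda_i)K_{ij},\qquad K_{ij}:=\kappa+\lambda_i\lambda_j .
\end{equation}
This scale is used throughout Section 3.

We shall have to replace $M$ by a parallel hypersurface, so we work with a slightly larger class. Call a closed connected hypersurface \emph{admissible} if $\Lambda\ge1$ and, in the normalized scale, there are $u_1,\dots,u_d\in C^\infty(\R)$ with
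$$\|u_k\|_{C^4(\R)}\le10^{-d},\qquad \tr\big(A^k-u_k(A)\big)\ \text{ constant}.$$
This property is unaffected by reversing $\nu$. Let $\|q\|_1$ be the sum of the absolute values of the coefficients of a polynomial $q$. On an admissible hypersurface, if $\deg q\le d$ and $\|q\|_1\lesssim7^d$, then
\begin{equation}\label{poly}
\tr q(A)=\mathrm{const}+\tr u(A),\qquad \|u\|_{C^4(\R)}\le\eps .
\end{equation}

Square brackets denote divided differences. For $A$ diagonal, the Daleckii--Krein formula reads
\begin{equation}\label{DK}
\frac{d^k}{dt^k}\Big|_{t=0}\tr u(A+tZ)=(k-1)!\sum u'[\lambda_{i_1},\dots,\lambda_{i_k}]\,Z_{i_1i_2}\cdots Z_{i_ki_1}.
\end{equation}
So the first four derivatives of $A\mapsto\tr u(A)$ are $\lesssim\|u\|_{C^4}$. We also use Landau's inequality along geodesics, in the form
\begin{equation}\label{landau}
|T|\le\eps\ \text{ and }\ |\nabla^2T|\lesssim1\ \text{ on }M\quad\Longrightarrow\quad|\nabla T|\le\eps .
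\end{equation}

\subsection{A Simons identity with a test polynomial}

\begin{lem}\label{bounds}
On an admissible hypersurface, $|\nabla A|+|\nabla^2A|\lesssim1$.
\end{lem}

\begin{proof}
Let $\mathcal F(A)=\tr u_1(A)$ and $L=\sum(I-u_1'(A))_{ij}\nabla_i\nabla_j$. Differentiate the constant $\tr A-\mathcal F(A)$ twice and commute derivatives. This gives
$$LA=\mathcal F''(\nabla A,\nabla A)+\mathcal P(A),$$
where $\mathcal P$ and its first two derivatives are $\lesssim1$. Put $v_k=|\nabla^kA|^2$. From this equation and its first derivative,
$$Lv_0\ge v_1-n^C,\qquad Lv_1\ge v_2-E_1,\qquad E_1=\eps v_1^2+n^Cv_1 .$$
Once $v_1\lesssim1$ is known we have $Lv_1\ge v_2-n^C$, and a second differentiation gives $Lv_2\ge v_3-E_2$ with $E_2=n^C(1+v_2^{3/2})$.

For $k=1$, and then for $k=2$, let $w=(1+50\max v_{k-1}+v_{k-1})v_k$. The cross term in $Lw$ is at most
$$9\sqrt{v_{k-1}v_{k+1}}\,v_k\le\tfrac12v_k^2+50\,v_{k-1}v_{k+1}.$$
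Hence $Lw\ge\frac12v_k^2-n^C(v_k+E_k)$. At a maximum point of $w$ we get $v_k\lesssim1$. Therefore $v_k\le w\lesssim1$ everywhere.
\end{proof}

\begin{lem}\label{identity}
Let $M$ be admissible, and let $\phi$ be a real polynomial with $3\deg\phi\le d$ and $\|\phi\|_1\lesssim7^{d/3}$. Write $\phi_i=\phi(\lambda_i)$ and $\phi_{ij}=\phi[\lambda_i,\lambda_j]$. Then at every point
\begin{equation}\label{key}
\sum_{\lambda_i>\lambda_j}\phi_{ij}(\phi_i-\phi_j)^2K_{ij}+\sum_{i,j,l}\phi_{ij}\phi_{jl}\phi_{li}\,h_{ijl}^2=O(\eps).
\end{equation}
The right side is zero if $f_1,\dots,f_d$ are constant.
\end{lem}

\begin{proof}
The polynomial $w(s,t)=(\phi(t)-\phi(s))\,\phi[s,t]^2=\sum w_{pq}s^pt^q$ is antisymmetric. It has degree less than $d$ in each variable, and $\|w\|_1\lesssim7^d$. By \eqref{DK},
\begin{multline*}
\sum_{p,q}\frac{w_{pq}}{q+1}\tr\big(A^p\,\nabla^2f_{q+1}\big)\\
=\sum_{i,j}w(\lambda_i,\lambda_j)h_{jjii}+\sum_{i,j,l}\frac{w(\lambda_i,\lambda_j)-w(\lambda_i,\lambda_l)}{\lambda_j-\lambda_l}\,h_{ijl}^2 .
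\end{multline*}
By admissibility and Lemma \ref{bounds}, $|\nabla^2f_{q+1}|\lesssim10^{-d}$, so the left side is $O(\eps)$. By antisymmetry and \eqref{ricci}, the first sum on the right is the first sum in \eqref{key}.

In the second sum $h_{ijl}$ is symmetric, so we may average its coefficient over the cyclic permutations of $i,j,l$. The average is
$$\frac{(\phi_i-\phi_j)^3+(\phi_j-\phi_l)^3+(\phi_l-\phi_i)^3}{3(\lambda_i-\lambda_j)(\lambda_j-\lambda_l)(\lambda_l-\lambda_i)}=\phi_{ij}\phi_{jl}\phi_{li},$$
because $x^3+y^3+z^3=3xyz$ when $x+y+z=0$. Coincident eigenvalues are covered by continuity.
\end{proof}

For $\phi(z)=z$, formula \eqref{key} is Simons' identity.

\subsection{The largest principal curvatures}
Put $c_0=10^{-6}$ and $\delta=c_0^2/(100n)$. For $c_0/2\le a\le1$ let $t_a$ be the increasing affine map of $[-1,a-\delta]$ onto $[-1,1]$. Let $T$ be the Chebyshev polynomial of degree $d'=\lfloor d/3\rfloor-1$, and put
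$$q_a(z)=T(t_a(z))/T(t_a(a)).$$
Since $\|t_a\|_1\le3$, the Chebyshev recursion gives $\|q_a\|_1\le7^{d'}$. The function $q_a$ is positive and increasing on $[a-\delta,a]$, and $q_a(a)=1$. Moreover
$$T(t_a(a))\ge T(1+\delta)\ge\tfrac12(1+\sqrt{2\delta})^{d'}\ge\tfrac12n^{c\Gamma}.$$
So Markov's inequality gives
\begin{equation}\label{cheb}
|q_a|+|q_a'|\le\eps\ \text{ on }[-1,a-\delta],\qquad |q_a|+|q_a'|\lesssim1\ \text{ on }[-1,a].
\end{equation}

\begin{lem}\label{edge}
Let $M$ be admissible, with $a_*:=\max_M\lambda_{\max}\ge c_0$. There is an integer $\mu\ge1$ such that, at every point, $\mu$ principal curvatures lie in $[a_*-\eps,a_*]$ and the others lie below $a_*-\delta$.
\end{lem}

\begin{proof}
Consider a point where $a:=\lambda_{\max}\ge c_0/2$. Call $i$ \emph{high} if $\lambda_i\ge a-\delta$, and \emph{low} otherwise. Let $b$ be the least high eigenvalue, and apply \eqref{key} to
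$$\phi(z)=(z-b)\,q_a(z).$$

All $\phi_{ij}$ are $\lesssim1$ in absolute value. They are non-negative if $i,j$ are both high, and $O(\eps)$ if both are low. If $i$ is high and $j$ is low, then $\phi_i\ge0$ and $|\lambda_j-b|\le\lambda_i-\lambda_j$, so $\phi_{ij}\ge-|q_a(\lambda_j)|\ge-\eps$. Hence the second sum in \eqref{key} is at least $-\eps$, and the first is at most $\eps$.

We now bound the terms of the first sum from below. A pair of low indices contributes $O(\eps)$. Let $i$ be high and $j$ low. If $K_{ij}\ge0$, the term is at least $-\eps$. If $K_{ij}<0$, then $\lambda_i>0>\lambda_j$ and $|K_{ij}|\le\lambda_i|\lambda_j|\le\lambda_i-\lambda_j$, so the term is at least $-\phi_i^3-\eps$. Pairs of high indices contribute non-negative terms. Among them, a pair with $\lambda_i>\lambda_j=b$ contributes
$$\frac{\phi_i^3K_{ij}}{\lambda_i-b}\ge\frac{c_0^2}{16\delta}\,\phi_i^3\ge2n\,\phi_i^3 .$$
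Adding up gives $n\sum_{i\text{ high}}\phi_i^3\le\eps$. Since $\phi(a)=a-b$, we conclude that $a-b\le\eps$.

Next let $q=q_{a_*}$. At a point where $a\ge a_*-\delta$ and there are $\mu$ high indices, \eqref{cheb} gives
$$\tr q(A)=\mu q(a)+O(\eps),\qquad \tr\big((a_*-A)q(A)\big)=\mu(a_*-a)q(a)+O(\eps).$$
By \eqref{poly} both traces oscillate by at most $\eps$ on $M$. Comparing with a point where $a=a_*$, we get $\mu q(a)\ge1/2$, and then $a_*-a\le\eps$. So the non-empty closed set $\{a\ge a_*-\delta\}$ is also open, and it equals $M$. The gap shows that $\mu$ is constant.
\end{proof}

We call these $\mu$ principal curvatures the \emph{top cluster}.

More generally, suppose that a group of principal curvatures stays within $\eps$ of a constant $\ell$, and at distance at least $n^{-C}$ from the others. Let $E$ be the corresponding subbundle, $\Pi$ the projection onto it, and $B=(A-\ell)\Pi$. Writing $B$ as a contour integral of the resolvent, we get from Lemma \ref{bounds} and \eqref{landau}
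\begin{equation}\label{block}
|B|+|\nabla B|\le\eps,\qquad|\nabla^2B|\lesssim1 .
\end{equation}
For $e_i,e_j\in E$, $e_p\perp E$ and any $l$,
\begin{equation}\label{frame}
(\nabla_lB)_{ij}=h_{ijl},\qquad(\nabla_l\Pi)_{ip}=\frac{h_{ipl}}{\lambda_i-\lambda_p}.
\end{equation}
By the Codazzi equation it follows that $|\nabla_e\Pi|\lesssim|\nabla B|$ for unit vectors $e\in E$.

\subsection{The reflection}
Keep the hypotheses of Lemma \ref{edge}. Fix a constant $\ell$ with $|\ell-a_*|\le\eps$, and let $E,\Pi,B$ belong to the top cluster. If $\mu=1$, pass to a cover on which $E$ has a unit section. Put
$$\omega^2=\ell^2+\kappa,\qquad \xi=\ell\nu-\kappa X,\qquad X^*=X+\frac{2\xi}{\omega^2},\qquad\nu^*=\nu-\frac{2\ell\xi}{\omega^2}.$$
Thus $X^*$ is the antipode of $X$ on the tangent hypersphere of curvature $\ell$. The map $(X,\nu)\mapsto(X^*,\nu^*)$ is a linear involution with coefficients bounded by $C$. A direct computation gives
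\begin{equation}\label{star}
\begin{gathered}
dX^*=\frac{2\ell}{\omega^2}\,dX\circ(z_*-A),\qquad z_*=\frac{\ell^2-\kappa}{2\ell}.
\end{gathered}
\end{equation}
Where $X^*$ is an immersion, it has unit normal $\nu^*$ and shape operator $r(A)$, with
$$r(z)=z_*+\frac{(\ell-z_*)^2}{z-z_*}.$$

For a unit vector $e\in E_x$ let $\gamma:[0,\pi/\omega]\to M$ be the curve with $\gamma'(0)=e$, $\gamma'\in E$ and $\Pi\nabla_{\gamma'}\gamma'=0$. These curves are the projections of the orbits of a flow on the unit sphere bundle of $E$. When $\mu=1$ we use only the chosen unit section.

\begin{lem}\label{reflect}
There are a surjective local diffeomorphism $\sigma:M\to M$ and a function $\Psi$ such that $X^*(x)=\exp_{X(\sigma x)}\big(\Psi(x)\nu(\sigma x)\big)$ and the following hold.
\begin{enumerate}
\item[(a)] The maps $X\circ\sigma-X^*$ and $\nu\circ\sigma-\nu^*$ are $O(\eps)$ in $C^1$, and $\Psi$ is $O(\eps)$ in $C^2$. The first three derivatives of $\sigma$ and $\Psi$ are $\lesssim1$.
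\item[(b)] Every principal curvature is at distance at least $c$ from $z_*$, and only the top cluster lies above $z_*$. The ordered eigenvalues of $A(\sigma x)$ and of $r(A(x))$ differ by at most $\eps$.
\item[(c)] $|\Psi(x)|\lesssim\Lambda\int_\gamma(|B|+|\nabla B|^2)$ for each of the curves $\gamma$ starting at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Along $\gamma$ write $e=\gamma'$ and $P=\ell X+\nu$. Differentiating in $\R^{n+2}$,
$$P'=-Be,\qquad\xi'=-\omega^2e-\ell Be,\qquad e'=\xi+\langle Be,e\rangle\nu+(\nabla_e\Pi)e .$$
So $\xi$ is a harmonic oscillator of frequency $\omega$, up to small forcing. At the endpoint $y=\gamma(\pi/\omega)$,
$$|P(y)-P(x)|\le\int_\gamma|B|,\qquad|\xi(y)+\xi(x)|\lesssim J:=\int_\gamma(|B|+|\nabla B|)\le\eps .$$
The involution fixes $P$ and reverses $\xi$. Also $\omega^2X=\ell P-\xi$ and $\omega^2\nu=\kappa P+\ell\xi$. Therefore
\begin{equation}\label{close}
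|X(y)-X^*(x)|+|\nu(y)-\nu^*(x)|\lesssim J .
\end{equation}

Since $|\lambda_i|\le1$ and $\kappa\le1$, the normal exponential map of a neighborhood of $y$ is a diffeomorphism onto a set containing the ball of radius $c$ about $X(y)$. Its inverse consists of the foot point $\pi_y$ and the signed distance $\varrho_y$. By Lemma \ref{bounds} their first three derivatives are $\lesssim1$. Define
$$\sigma(x)=\pi_y(X^*(x)),\qquad\Psi(x)=\varrho_y(X^*(x)).$$
These values do not change when $y$ is moved slightly. The point $y$ depends continuously on $(x,e)$, and the unit sphere of $E_x$ is connected if $\mu\ge2$. So $\sigma$ and $\Psi$ are well defined and smooth, and their first three derivatives are $\lesssim1$. Now (a) follows from \eqref{close} and \eqref{landau}.

For a unit vector $v$ we have $|d(\nu\circ\sigma)v|\le|d(X\circ\sigma)v|$, so $|d\nu^*v|\le|dX^*v|+\eps$. Since the involution is bounded, $|dX^*v|+|d\nu^*v|\ge c$. Hence $|dX^*v|\ge c$. By \eqref{star} the spectrum stays at distance $c$ from $z_*$. By (a), $\sigma$ is a local diffeomorphism, and it is onto because $M$ is closed and connected.

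Again by (a), the first and second fundamental forms of $X^*$ and $X\circ\sigma$ differ by $O(\eps)$. The minimax principle then compares the eigenvalues. Suppose that a principal curvature $z$ outside the top cluster were above $z_*$. Then
$$r(z)-\ell=\frac{(\ell-z_*)(\ell-z)}{z-z_*}\ge\ell-z\ge\frac\delta2,$$
contradicting $r(z)\le a_*+\eps$. This proves (b).

Finally let $v=X^*(x)-X(y)$. Taylor's formula gives $|\Psi(x)|\le|\langle\nu(y),v\rangle|+n^C|v|^2$. Since $P(x)=\ell X^*(x)+\nu^*(x)$,
$$\langle\nu(y),v\rangle=\langle P(y)-P(x),X^*(x)\rangle+\tfrac\ell2|v|^2 .$$
Together with $|X^*|=\Lambda$ and \eqref{close}, this yields (c).
\end{proof}

Write the principal curvatures in the \emph{unit} sphere as $\cot\theta_j$, with $0<\theta_1\le\dots\le\theta_n<\pi$. Extend the sequence to all $j\in\mathbb Z$ by $\theta_{j+n}=\theta_j+\pi$, and let $\Lambda\ell=\cot\alpha$ with $0<\alpha<\pi/2$. In these terms $\Lambda z_*=\cot2\alpha$, and $r$ is the map $\theta\mapsto2\alpha-\theta$. By (b), $\theta_\mu<2\alpha<\theta_{\mu+1}$. So for every $j$ the angles $\theta_j(\sigma x)$ and $2\alpha-\theta_{\mu+1-j}(x)$ lie in the same component of $\R\setminus\pi\mathbb Z$, and
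\begin{equation}\label{angles}
\big|\cot\theta_j(\sigma x)-\cot\big(2\alpha-\theta_{\mu+1-j}(x)\big)\big|\le\eps\Lambda .
\end{equation}
If $2\alpha<\theta<\pi/2$, then $\cot(2\alpha-\theta)\le-\cot\theta$. Thus, in the normalized scale, any positive principal curvature $z$ at $x$ outside the top cluster satisfies
\begin{equation}\label{mirror}
\lambda_{\min}(\sigma x)\le-z+\eps .
\end{equation}

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to two reflections}
Let $f_1,\dots,f_m$ be constant. Simons' identity reads
$$|\nabla A|^2=-\sum_{i<j}(\lambda_i-\lambda_j)^2K_{ij},$$
and its right side is a polynomial in $f_1,f_2,f_3$, hence constant. If all $K_{ij}\ge0$ at one point, then $A$ is parallel and we are done. So we assume that $\lambda_{\max}\lambda_{\min}<-1$ everywhere, that is,
\begin{equation}\label{spread}
\theta_n-\theta_1>\pi/2 .
\end{equation}
Then $\Lambda>1$, and $M$ is admissible with $u_k=0$. Choose $\nu$ so that $a_*=1$.

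For an admissible hypersurface with $a_*=1$, let $\tau$ be the maximum of $1/\Lambda$ and of the absolute values of the normalized principal curvatures outside the top cluster. The proof of the following statement is postponed to the end of the section.

\begin{asser}\label{shift}
If $\tau<10^{-3}$ for $M$, then some parallel hypersurface of $M$ is admissible and satisfies \eqref{spread}, $a_*=1$ and $\tau\ge10^{-3}$.
\end{asser}

A hypersurface parallel to an isoparametric one is isoparametric. So from now on we assume only that $M$ is admissible, with \eqref{spread}, $a_*=1$ and $\tau\ge10^{-3}$.

Then $\max_M(-\lambda_{\min})\ge c_0$ in the normalized scale. Indeed, if $\tau=1/\Lambda$, then \eqref{spread} gives $-\lambda_{\min}>\kappa\ge c_0$. Otherwise some principal curvature outside the top cluster equals $\pm\tau$, and in the positive case we use \eqref{mirror}.

Lemmas \ref{edge} and \ref{reflect} therefore apply to both $\nu$ and $-\nu$. We obtain multiplicities $\mu_\pm$, maps $\sigma_\pm$ and $r_\pm$, and angles $\alpha,\beta\in[c/\Lambda,C/\Lambda]$. In the sense of \eqref{angles},
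\begin{equation}\label{two}
\theta_j\circ\sigma_+\approx2\alpha-\theta_{\mu_++1-j},\qquad\theta_j\circ\sigma_-\approx-2\beta-\theta_{1-\mu_--j}.
\end{equation}

\subsection{All principal curvatures are almost constant}
Divide $\mathbb Z$ into consecutive blocks $I_k$, $k\in\mathbb Z$, whose lengths alternate between $\mu_+$ and $\mu_-$, with $I_1=\{1,\dots,\mu_+\}$. Put $\vartheta_k=k(\alpha+\beta)-\beta$. The first reflection in \eqref{two} takes $(I_k,\vartheta_k)$ to $(I_{2-k},\vartheta_{2-k})$. The second takes it to $(I_{-k},\vartheta_{-k})$. We claim that
\begin{equation}\label{cluster}
|\theta_j-\vartheta_k|\le\eps/\Lambda\quad\text{on }M,\qquad\text{for }j\in I_k,\ |k|\le n+1 .
\end{equation}

Suppose that $u,v$ lie in one component of $\R\setminus\pi\mathbb Z$, with $|v|\le Cn/\Lambda$ and $|\cot u-\cot v|\le\eps\Lambda$. Then $\sqrt{1+z^2}\ge c\Lambda/n$ for all $z$ between $\cot u$ and $\cot v$. Hence $|u-v|\le\eps/\Lambda$.

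By this remark, Lemma \ref{edge} gives \eqref{cluster} for $k=0,1$. The maps $\sigma_\pm$ are onto, so \eqref{two} carries the estimate from $I_{1-p}$ to $I_{p+1}$, and from $I_p$ to $I_{-p}$. Each step adds at most one fixed $\eps/\Lambda$ to the error, and there are at most $n+1$ steps. This proves the claim.

Define $g\le n$ by $n+1\in I_{g+1}$. Then
$$\pi=\theta_{n+1}-\theta_1=g(\alpha+\beta)+O(\eps/\Lambda),\qquad\text{so}\qquad\Lambda\le Cn .$$
Also $n\in I_g$, since $\theta_n=\theta_0+\pi$. We may now \emph{return to the unit sphere}, at the cost of a fixed power of $n$ in each estimate. The principal curvatures form $g$ clusters, indexed by $I_1,\dots,I_g$. Each is within $\eps$ of a constant, and they are separated by at least $c/n$. Since the sequence $\theta_j$ is periodic modulo $\pi$, we read the cluster index modulo $g$.

Let $E_k$, $\Pi_k$ and $\mu_k$ be the bundle, projection and rank of the $k$-th cluster. Put $\eta_k=\tr(A\Pi_k)/\mu_k$, let $\ell_k$ be the mean value of $\eta_k$ on $M$, and set $B_k=(A-\ell_k)\Pi_k$. Then \eqref{block} and \eqref{frame} hold for every $k$. In particular,
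\begin{equation}\label{small}
h_{ijl}=O(\eps)\quad\text{whenever two of $i,j,l$ belong to the same cluster.}
\end{equation}
From now on, $\sigma_+$ and $\sigma_-$ are the maps constructed with the constants $\ell_1$ and $-\ell_g$ (divided by $\Lambda$ in the normalized scale).

\subsection{The contraction}
Let $\|\cdot\|$ be the $L^2$ norm for the volume measure of total mass one. The metric $\mathfrak g=|dX|^2+|d\nu|^2$ is comparable with the induced one up to a factor $n^C$. For a function $f$ put
$$[f]=\inf_{t\in\R}\|f-t\|+\big\||df|_{\mathfrak g}\big\|,\qquad\text{and let}\qquad N=\sum_{k=1}^g[\eta_k].$$
We shall prove that $N\le\eps N$.

\begin{lem}\label{traceless}
$\|B_k\|\lesssim[\eta_k]$ for every $k$.
\end{lem}

\begin{proof}
Let $U=B_k-(\eta_k-\ell_k)\Pi_k$ be the trace-free part. It suffices to show that $\|U\|\lesssim\|\nabla\eta_k\|$. Let $i,j,l$ range over $E_k$ and $p$ over $E_k^\perp$. Commas denote derivatives for the projected connection $D$ on $E_k$. By \eqref{frame}, $U_{ij,l}=h_{ijl}-\delta_{ij}e_l(\eta_k)$.

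Consider $V=\sum(U_{ij}U_{lj,i}-U_{lj}U_{ij,i})e_l$. By \eqref{frame} and \eqref{small}, its divergence along $E_k^\perp$ is $O(\eps|V|)$. Hence
$$\operatorname{div}V=\sum U_{ij,l}U_{lj,i}-\sum_j\Big(\sum_iU_{ij,i}\Big)^2+\sum U_{ij}(U_{lj,il}-U_{lj,li})+O(\eps|V|).$$
Since $h_{ijl}$ is symmetric and $\sum_iU_{ij,i}=(\mu_k-1)e_j(\eta_k)$, the first two terms together are at least $\sum U_{ij,l}^2-n^C|\nabla\eta_k|^2$.

The commutator in the third term is the curvature of $D$ applied to $U$, plus the derivative of $U$ in the direction $[e_l,e_i]^\perp$. In the directions of $E_k$ we have $\nabla\Pi_k=O(\eps)$. So by the Gauss equation the curvature of $D$ in these directions is that of the constant curvature $1+\ell_k^2$, up to $O(\eps)$. It contributes $(\mu_k(1+\ell_k^2)+O(\eps))|U|^2$. Next,
$$[e_l,e_i]^\perp=\sum_ph_{ilp}\Big(\frac1{\lambda_i-\lambda_p}-\frac1{\lambda_l-\lambda_p}\Big)e_p=O(\eps|U|),$$
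and $|DU|\le\eps$. So this direction contributes $O(\eps|U|^2)$. Altogether
$$\operatorname{div}V\ge\tfrac12\sum U_{ij,l}^2+\tfrac12|U|^2-n^C|\nabla\eta_k|^2,$$
and we integrate over $M$.
\end{proof}

Let $f$ be smooth, with $|f''|\lesssim1$, on the intervals spanned by the clusters. Expand $f$ to first order at each $\ell_k$. The trace of the remainder, and its gradient, are $\lesssim\sum_k|B_k|(|B_k|+|\nabla B_k|)$. By \eqref{block} and Lemma \ref{traceless},
\begin{equation}\label{linear}
\Big[\tr f(A)-\sum_k\mu_kf'(\ell_k)\eta_k\Big]\le\eps N .
\end{equation}

\begin{lem}\label{frozen}
$[\eta_1]+[\eta_g]+[\tr A]+[\tr r_+(A)]+[\tr r_-(A)]\le\eps N$.
\end{lem}

\begin{proof}
In this proof principal curvatures are normalized. Let $p$ be a polynomial with $\deg p<d$ and $\|p\|_1\lesssim7^d$, such that $|p'|\lesssim1$ on the clusters. Apply \eqref{poly} to a primitive $q$ of $p$, and then apply \eqref{linear} to $q-u$. This gives
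$$\Big[\sum_k\mu_kp(\ell_k)\eta_k\Big]\le\eps N .$$
The choice $p=1$ bounds $[\tr A]$. The choice $p=q_{a_*}$ bounds $[\eta_1]$, by \eqref{cheb}. Finally take
$$p(z)=R^{-2}\sum_{0\le i<\lfloor d/2\rfloor}\Big(1-\frac{(z-z_*)^2}{R^2}\Big)^i,\qquad R=1+|z_*|\le C .$$
Then $\|p\|_1\le2^d$. By Lemma \ref{reflect}(b), $p(\ell_k)=(\ell_k-z_*)^{-2}+O(\eps)$ for all $k$. Since $r_+'$ is a bounded constant multiple of $(z-z_*)^{-2}$, \eqref{linear} bounds $[\tr r_+(A)]$. Reversing $\nu$ gives the other two terms.
\end{proof}

Write $\sigma=\sigma_+$ and $r=r_+$. In the unit sphere the involution $(X,\nu)\mapsto(X^*,\nu^*)$ is orthogonal. So Lemma \ref{reflect}(a) gives $\sigma^*\mathfrak g=(1+O(\eps))\mathfrak g$. The volume density of $\mathfrak g$ is $\prod_j(1+\lambda_j^2)^{1/2}$, which is constant up to a factor $1+O(\eps)$. Thus the covering map $\sigma$ has Jacobian $1+O(\eps)$. It is therefore a diffeomorphism, and
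\begin{equation}\label{isom}
[f\circ\sigma]=(1+O(\eps))[f]\qquad\text{for every function }f .
\end{equation}

Put $\psi=\Psi\circ\sigma^{-1}$, which is $O(\eps)$ in $C^2$. Then $X^*\circ\sigma^{-1}$ is the normal graph $\cos\psi\,X+\sin\psi\,\nu$. Its shape operator $A^\psi$ at $\sigma x$ is conjugate to $r(A(x))$. On the other hand, the usual variation formula gives
\begin{equation}\label{graph}
A^\psi=A+\nabla^2\psi+\psi(I+A^2)+\mathcal R .
\end{equation}
Here $\mathcal R$ is a smooth function of $A,\nabla A,\psi,\nabla\psi,\nabla^2\psi$ which vanishes to second order in the last three arguments. By Lemma \ref{bounds}, $\|\mathcal R\|_{H^1}\le\eps\|\psi\|_{H^3}$.

\begin{lem}\label{height}
$\|\psi\|_{H^3}\le\eps N$.
\end{lem}

\begin{proof}
Consider the flow that defines the curves $\gamma$, on the unit sphere bundle of $E_1$. Its divergence for the natural measure is $\sum_{e_p\perp E_1}\langle(\nabla_p\Pi_1)e,e_p\rangle$, which is $O(\eps)$ by \eqref{frame} and \eqref{small}. So Lemma \ref{reflect}(c), averaged over $e$, gives
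$$\|\psi\|\lesssim\|B_1\|+\big\||\nabla B_1|^2\big\| .$$
Integration by parts and \eqref{block} give $\int|\nabla B_1|^4\lesssim\int|B_1||\nabla B_1|^2$. Hence $\||\nabla B_1|^2\|\lesssim\|B_1\|$. By Lemmas \ref{traceless} and \ref{frozen},
$$\|\psi\|\lesssim[\eta_1]\le\eps N .$$

The trace of \eqref{graph} is
$$\Delta\psi=(\tr r(A))\circ\sigma^{-1}-\tr A-(n+|A|^2)\psi-\tr\mathcal R .$$
As $\Delta\psi$ has mean zero, Lemma \ref{frozen} and \eqref{isom} give
$$\|\Delta\psi\|_{H^1}\lesssim\eps N+\|\psi\|_{H^1}+\eps\|\psi\|_{H^3}.$$
The curvature of $M$ and its first derivative are $\lesssim1$. So integration by parts yields $\|\psi\|_{H^3}\lesssim\|\Delta\psi\|_{H^1}+\|\psi\|$ and $\|\nabla\psi\|^2\le\|\psi\|\|\Delta\psi\|$. After absorbing terms on the left, we obtain $\|\psi\|_{H^3}\lesssim\eps N+\|\psi\|$.
\end{proof}

Let $\Theta_k=\sum_{j\in I_k}\theta_j$. Up to an additive constant, $\Theta_k=G_k(A)$, where
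$$G_k(Z)=\frac1{2\pi\sqrt{-1}}\oint\operatorname{arccot}z\,\tr(z-Z)^{-1}\,dz$$
and the contour is a circle of radius $c/n$ about $\ell_k$. The first two derivatives of $G_k$ near $A$ are $\lesssim1$. So \eqref{graph} and Lemma \ref{height} give $[G_k(A^\psi)-G_k(A)]\le\eps N$.

Now $r$ is the map $\theta\mapsto2\alpha-\theta$, so $G_k(A^\psi)\circ\sigma+\Theta_{2-k}$ is constant. By \eqref{isom}, and by the same argument for $\sigma_-$,
$$[\Theta_k]\le(1+\eps)[\Theta_{2-k}]+\eps N,\qquad[\Theta_k]\le(1+\eps)[\Theta_{-k}]+\eps N .$$
Combining the two gives
\begin{equation}\label{chain}
[\Theta_k]\le(1+\eps)[\Theta_{k-2}]+\eps N .
\end{equation}
Apply \eqref{linear} to the function equal to $\operatorname{arccot}$ near the $k$-th cluster and to zero near the others. We get
\begin{equation}\label{convert}
\Big[\Theta_k+\frac{\mu_k}{1+\ell_k^2}\,\eta_k\Big]\le\eps N .
\end{equation}
With Lemma \ref{frozen} this gives $[\Theta_0]+[\Theta_1]\le\eps N$. Iterating \eqref{chain} at most $n$ times, we get $[\Theta_k]\le\eps N$ for all $k$. Then \eqref{convert} gives $N\le\eps N$.

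Hence $N=0$, and Lemma \ref{traceless} shows that every $B_k$ vanishes. So the principal curvatures are the constants $\ell_k$. This proves Theorem \ref{main}, subject to the assertion.

\begin{proof}[Proof of Assertion \ref{shift}]
We first sharpen the bound on the top cluster, in the normalized scale. In Simons' identity every negative $K_{ij}$ is at least $-\tau$, while $K_{ij}\ge1/2$ inside the top cluster. So at each point the cluster has width $\lesssim\tau^{1/2}$. Its trace varies by at most $2n\tau$ over $M$, because $f_1$ is constant. Hence its members $z$ satisfy $|1-z|\lesssim\tau^{1/2}$. Taking the geometric mean with $|1-z|\le\eps$, we get $|1-z|\le\frac12\tau^{1/4}$.

Put $\Lambda_1=\tau\Lambda\ge1$ and $y=z/\tau$. In the variable $y$, the spectrum lies in the two intervals
$$J_0=[-1,1],\qquad J_1=\{|1-\tau y|\le\tfrac12\tau^{1/4}\}\subset[900,\infty).$$
Let $\widetilde M$ be the parallel hypersurface with angles $\theta_j+\operatorname{arccot}(10\Lambda_1)$. These angles lie in $(0,\pi)$ and satisfy \eqref{spread}. The principal curvatures of $\widetilde M$ are
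$$\Lambda_1\,\frac{10y-\Lambda_1^{-2}}{y+10}.$$
On $J_1$ they lie in $[9\Lambda_1,10\Lambda_1]$, and on $J_0$ they are at most $\frac{11}9\Lambda_1$ in absolute value. So $9\Lambda_1\le\widetilde\Lambda\le10\Lambda_1$ and $\widetilde a_*=1$. If $\Lambda_1=1$, then $1/\widetilde\Lambda\ge1/10$. If $\Lambda_1>1$, then $|y|=1$ occurs, and it gives a principal curvature of absolute value at least $\frac9{11}\Lambda_1$. Thus $\widetilde\tau\ge10^{-3}$ in both cases, once we know that $\widetilde M$ is admissible.

The normalized principal curvatures of $\widetilde M$ are
$$\zeta(y)=\frac{\Lambda_1}{\widetilde\Lambda}\cdot\frac{10y-\Lambda_1^{-2}}{y+10}.$$
Put $W(y)=y^{5d}(1-\tau y)^{40d}$. For $1\le k\le d$ and $|y+10|>1$ define
$$\rho_k(y)=\frac{W(y)}{2\pi\sqrt{-1}}\oint_{|s+10|=1}\frac{\zeta(s)^k}{W(s)(y-s)}\,ds .$$
This is $W$ times the principal part of $\zeta^k/W$ at $-10$. So $\zeta^k-\rho_k$ is a polynomial in $y$ of degree less than $45d\le m$. Its sum over the spectrum is therefore constant on $M$.

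On the contour, $|\zeta|\le13$ and $|W|\ge9^{5d}$. For complex $y$ we have $|W(y)|\le(2.04)^{5d}$ if $|y|\le2$, and $|W(y)|\le(2\tau)^{5d}$ if $|1-\tau y|\le\tau^{1/4}$. Hence $|\rho_k|\le50^{-d}$ on the first disc and $|\rho_k|\le50^{-d}\tau^{5d}$ on the second. By Cauchy's estimates the same bounds hold, up to a factor $C$, for the first four derivatives on $J_0$ and $J_1$ respectively.

For $j\le4$, the $j$-th derivative of the inverse function $y(\zeta)$ is at most $C|y+10|^{j+1}$. So passing to the variable $\zeta$ costs a factor $C$ on $J_0$, and a factor $C\tau^{-8}$ on $J_1$. Therefore $u_k(\zeta):=\rho_k(y(\zeta))$ has $C^4$ norm at most $C\,50^{-d}$ on the intervals $\zeta(J_0)$ and $\zeta(J_1)$.

These intervals are at distance at least $1/2$. Extend $u_k^{(4)}$ smoothly from each of them, integrate four times, and cut off. This gives a smooth function on $\R$ of $C^4$ norm at most $C\,50^{-d}\le10^{-d}$. Since $\tr(\widetilde A^k-u_k(\widetilde A))$ is constant, $\widetilde M$ is admissible.
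\end{proof}

\end{document}
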